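\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\PSLC}{{\bf PSL}(2,\mathbb C)}
\newcommand{\D}{\mathbb D}
\newcommand{\Ho}{{\mathbb H}^{3}}
\newcommand{\M}{{\bf M}}
\newcommand{\G}{\mathcal G}
\newcommand{\Su}{\mathcal S}
\newcommand{\Stop}{\mathcal S^{\rm top}_\epsilon}
\newcommand{\Sgeo}{\mathcal S^{\rm geo}_\epsilon}
\newcommand{\Li}{\mathcal L}
\newcommand{\Col}{\mathcal D}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\An}{\mathcal A}
\newcommand{\en}{{\bf e}}
\newcommand{\tn}[1]{\|#1\|_{\mathcal T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]

\begin{document}

\title[Random surfaces]{The number and distribution of random essential surfaces in a closed hyperbolic three manifold}
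\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the two conjectures of Kahn, Markovi\'c and Smilga on random nearly Fuchsian surfaces in a closed hyperbolic three manifold $\M$. Counted by area, these surfaces equidistribute. Counted by genus, almost all of them are covers of a totally geodesic surface of least genus, provided $\M$ has one. We also find an asymptotic formula for the number of all surface subgroups of genus at most $g$ in a suitable finite cover of $\M$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\M=\Gamma\backslash\Ho$ is a closed oriented hyperbolic 3-manifold. A surface subgroup of genus $g\ge2$ is a subgroup of $\Gamma$ isomorphic to the fundamental group of the closed orientable surface of genus $g$.

\begin{definition}
We write $s(\M,g)$ for the number of conjugacy classes of surface subgroups of genus at most $g$. We write $\Su_\epsilon$ for the set of conjugacy classes of surface subgroups whose limit set is a $(1+\epsilon)$-quasicircle, that is, the image of a round circle under a $(1+\epsilon)$-quasiconformal map of the sphere.
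\end{definition}

Kahn and Markovi\'c proved that $\Su_\epsilon$ is non-empty for every $\epsilon>0$ \cite{km-immersing}. Improving on Masters \cite{masters}, they then showed \cite{km-counting} that
\begin{equation}\label{km}
(c_1g)^{2g}\le s(\M,g)\le(c_2g)^{2g}
\end{equation}
for large $g$, and conjectured that $s(\M,g)^{1/2g}/g$ has a limit $c(\M)$. For closed geodesics much more is known: Margulis found an asymptotic formula for their number, and Bowen and Margulis showed that a random one is equidistributed. This paper concerns the same two questions for surfaces.

Let $\G$ be the bundle of oriented tangent 2-planes of $\M$, and $\Li$ its Liouville probability measure. Geodesic planes foliate $\G$. An orientable closed totally geodesic surface gives two closed leaves, and a non-orientable one gives a single closed leaf, its orientation cover. We denote the normalized area measure of a closed leaf $Z$ by $\mu_Z$. For small $\epsilon$, each $\Sigma\in\Su_\epsilon$ is represented by a unique minimal surface. Lifting its area measure to $\G$, with both orientations, and normalizing, we obtain a probability measure $\mu(\Sigma)$. Let $\Sgeo(A)\subset\Su_\epsilon$ consist of the classes whose minimal surface has area at most $A$, and $\Stop(g)\subset\Su_\epsilon$ of those with genus at most $g$.

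Counting by area was introduced by Calegari, Marques and Neves \cite{cmn}, and the measures $\mu(\Sigma)$ were studied by Labourie \cite{labourie} and by Lowe and Neves \cite{lowe-neves}. Al Assal \cite{assal} showed that every convex combination of $\Li$ and the $\mu_Z$ is a limit of such measures as $\epsilon\to0$. Kahn, Markovi\'c and Smilga \cite{kms} asked which limits are typical. They average $\mu(\Sigma)$ over $\Sgeo(A)$, let $A\to\infty$ and then $\epsilon\to0$ along subsequences, and call the result a \emph{geometrical limiting measure}. \emph{Topological limiting measures} are defined likewise from $\Stop(g)$. (They use unoriented planes and the area of the conformal hyperbolic metric, which makes no difference here.) They proved that a geometrical limiting measure has a non-zero Liouville part, and that a topological one has none if a closed leaf exists. They conjectured that the former is $\Li$, and that the latter is carried by the closed leaves of least genus. We prove both conjectures in stronger forms.

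\begin{theorem}\label{thm-area}
For every weak-$*$ neighbourhood $\mathcal U$ of $\Li$ and all sufficiently small $\epsilon>0$, the proportion of $\Sigma\in\Sgeo(A)$ with $\mu(\Sigma)\in\mathcal U$ tends to $1$ as $A\to\infty$. Moreover, there is a universal constant $\kappa>0$ such that, as $\epsilon\to0$,
$$
\lim_{A\to\infty}\frac{\log|\Sgeo(A)|}{A\log A}=\frac1{2\pi}\Big(1+\frac\kappa4\epsilon^2+o(\epsilon^2)\Big).
$$
\end{theorem}

When we count by genus it is not necessary to let $\epsilon\to0$, and the random surface is exactly totally geodesic.

\begin{theorem}\label{thm-genus}
Suppose that $\M$ contains a closed totally geodesic surface. Let $h$ be the least genus of a closed leaf, and let $Z_1,\dots,Z_m$ be the closed leaves of genus $h$. For every sufficiently small $\epsilon>0$, the proportion of classes in $\Stop(g)$ that are covers of some $Z_i$ tends to $1$ as $g\to\infty$, and
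$$
|\Stop(g)|\sim m\,\Big(\Big\lfloor\frac{g-1}{h-1}\Big\rfloor!\Big)^{2h-2}.
$$
\end{theorem}

\begin{corollary}
The only geometrical limiting measure is $\Li$. If $\M$ contains a closed totally geodesic surface, the only topological limiting measure is $\frac1m\sum_i\mu_{Z_i}$.
\end{corollary}

The proof of Theorem \ref{thm-genus} also applies to the count in (\ref{km}), where nothing is assumed about the limit set.

\begin{theorem}\label{thm-cover}
Every closed hyperbolic 3-manifold has a finite cover $\M'$ for which
$$
s(\M',g)\sim 2m\,\Big(\Big\lfloor\frac{g-1}{h-1}\Big\rfloor!\Big)^{2h-2},
$$
where $h$ is the least genus of a surface subgroup of $\pi_1(\M')$ and $m=s(\M',h)$. In particular $c(\M')=1/(e(h-1))$.
\end{theorem}

Theorems \ref{thm-genus} and \ref{thm-cover} follow from one upper bound, proved in Section \ref{sec-upper}. We cut a surface into a part that locally covers a surface of small genus, and the remaining components. A subharmonic function shows that each remaining component has much more genus than boundary. Each component then costs a large power of $g$ in the count, much as a contour does in the Peierls argument of statistical mechanics. To count the components we use the spanning trees of \cite{km-counting} and the ``wafer-thin disks'' of \cite{kms}.

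For Theorem \ref{thm-area} we start from the observation in \cite{kms} that a random surface of bounded area nearly maximizes the ratio of genus to area. There the excess of this ratio is estimated up to a multiplicative constant, using a theorem of Rao \cite{rao}. We find the sharp constant, and show that it also bounds every part of a surface that has short boundary. A surface that spends a definite part of its area near a closed leaf then falls short of the maximum. The construction of extremal surfaces combines L.~Bowen's approximation of free groups \cite{bowen} with a version of the hamster wheels and umbrellas of Kahn and Wright \cite{kw}.

Our method does need $\epsilon\to0$ in Theorem \ref{thm-area}, and we leave the following open.

\begin{conjecture}
For each sufficiently small fixed $\epsilon$, the average of $\mu(\Sigma)$ over $\Sgeo(A)$ converges to $\Li$ as $A\to\infty$.
\end{conjecture}

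We use $|\cdot|$ for cardinality, length or area, as appropriate.

\section{The upper bound}\label{sec-upper}

\subsection{Admissible surfaces}

Fix an integer $h\ge2$ and constants $C_1\ge C_0\ge100$. Put $r=1/C_0$, and assume that the injectivity radius of $\M$ is at least $100r$. Suppose we are given the following data.
\begin{itemize}
\item A finite set $\Col$ of \emph{colours}, a point $p(D)\in\M$ for each $D\in\Col$, and a symmetric relation on $\Col$ called \emph{compatibility}. Each colour is compatible with at most $C_0$ colours.
\item A finite set $\ZZ$ of $\pi_1$-injective isometric immersions $\iota:Z\to\M$ of closed oriented surfaces, of genera $h_Z\in[h,C_1]$. Each $Z$ is presented as the standard quotient of a regular Euclidean $4h_Z$-gon with unit sides, by a piecewise smooth map that distorts lengths of paths by a factor at most $C_1$. Thus $Z$ has one vertex, $2h_Z$ edges and one face. No unit ball of $\M$ contains the vertices of more than $C_1$ members of $\ZZ$.
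\end{itemize}

\begin{definition}\label{def-adm}
Let $f:S\to\M$ be a $\pi_1$-injective isometric immersion of a closed oriented surface of genus $g$, with curvature in $[-C_0,-1]$. We call $f$ \emph{$(\eta,T)$-admissible} if there are a $C_1$-Lipschitz function $\phi:S\to(-\infty,T]$ and a Borel colouring $S\to\Col$ such that:
\begin{enumerate}
\item On $\{-1/C_1<\phi<T\}$ the function $\phi$ is smooth and $\Delta\phi\ge1/C_1$.
\item Let $U$ be the open set of points $x$ such that $\phi<0$ on the closed unit ball about $x$. There is an orientation preserving local diffeomorphism $\pi:U\to\bigsqcup_{Z\in\ZZ}Z$ that distorts lengths by a factor at most $2$ and satisfies $d(f,\iota\circ\pi)\le r$.
\item Points of colour $D$ are mapped within distance $r$ of $p(D)$, and points at distance at most $1$ have compatible colours.
\item The points of $\{\phi\ge1\}$ of any one colour have area at most $\eta g$.
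\end{enumerate}
\end{definition}

\begin{theorem}\label{thm-upper}
There is $\eta=\eta(h,C_0)>0$, and for every $k$ there is $T=T(h,C_0,C_1,k)$, such that the following holds for all $\M,\Col,\ZZ$ as above. For $g$ large, the $(\eta,T)$-admissible surfaces of genus $g$ that are not homotopic to a cover of a member of $\ZZ$ represent at most
$$
g^{-k}\Big(\frac g{e(h-1)}\Big)^{2g}
$$
conjugacy classes of subgroups of $\Gamma$.
\end{theorem}

It is essential that $\eta$ does not depend on $C_1$. In the proof, $C$ denotes constants that depend only on $h$ and $C_0$, while $C'$ may also depend on $C_1$. We choose $\eta$ first, then an auxiliary number $\theta>0$, small in terms of $\eta$, $C'$ and $k$, and then $T$.

\subsection{Cutting an admissible surface}

Fix an admissible surface. A \emph{tile} is a lift to $U$, under $\pi$, of the closed polygon of some $Z$. By uniqueness of lifts, distinct tiles have disjoint interiors and the union $W$ of all tiles is a finite cell complex. A unit ball meets at most $C'$ tiles.

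If $W=S$, then $\pi$ is a covering and $f$ is homotopic to $\iota\circ\pi$. So assume that $W\ne S$, and let $R_1,\dots,R_c$ be the components of $S\setminus W$. The completion $\ov R_i$ of $R_i$ in its path metric is a compact surface. Let it have genus $g_i$, and $b_i$ boundary circles made of $\ell_i$ edges in all. Put $N_i=\lceil|R_i|\rceil$.

\begin{lemma}\label{lemma-cut}
If $T$ is large in terms of $\theta$ and $C'$, and $g$ is large, then
$$
\ell_i\le\theta N_i,\qquad|R_i\cap\{\phi<1\}|\le\theta N_i,\qquad N_i\ge\frac1\theta,\qquad 2g_i\ge\frac{N_i}{20}.
$$
\end{lemma}

\begin{proof}
We first show that every $x\in R_i$ with $\phi(x)\le0$ is within distance $C'$ of a ball of radius $1/C'$ contained in $R_i\cap\{0<\phi<1\}$.

Suppose that $x\in U$. Moving $x$ slightly, assume that $\pi(x)$ is interior to the polygon, and try to lift all straight segments of the polygon starting at $\pi(x)$. Since $x$ lies in no tile, one of the lifts leaves $U$. It cannot meet a tile before doing so, for that tile would contain $x$. Hence $x$ is within distance $C'$ of a point $y\in R_i\setminus U$ with $\phi(y)\le0$. If $x\notin U$, take $y=x$.

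There is a point $z$ with $d(y,z)\le1$ and $\phi(z)=0$. The closed unit ball about $z$ misses $U$, so it lies in $R_i$. On the ball of radius $1/(2C_1^2)$ about $z$ we have $|\phi|\le1/(2C_1)$, and $\phi-d(z,\cdot)^2/C'$ is subharmonic there. By the maximum principle $\phi\ge1/C'$ at some point of this ball. A small ball about that point is as required.

Put $v(t)=|R_i\cap\{0<\phi<t\}|$. Since $\phi<0$ near the boundary edges of $R_i$, what we have shown gives
$$
\ell_i+|R_i\cap\{\phi<1\}|\le C'v(1).
$$
Let $1\le t\le T-2$. Take a piecewise linear function $\psi$ that vanishes near $(-\infty,0]$, quickly increases to $1$, and decreases from $1$ to $0$ on $[t,t+1]$. The restriction of $\psi(\phi)$ to $R_i$ has compact support, so
$$
\int_{R_i}\psi(\phi)\Delta\phi=-\int_{R_i}\psi'(\phi)|\nabla\phi|^2\le C_1^2\big(v(t+1)-v(t)\big).
$$
It follows that $v(t+1)\ge(1+C_1^{-3})v(t)$. Thus $v(1)/N_i$ is exponentially small in $T$, which proves the first two inequalities.

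If $W\neq\emptyset$ then $\ell_i\ge1$, and otherwise $N_1\ge4\pi(g-1)/C_0$. This gives the third inequality. The isoperimetric inequality for surfaces of curvature at most $-1$ \cite[\S2.2]{bz} gives
$$
|R_i|\le4\pi\max(0,-\chi(R_i))+|\partial\ov R_i|\le8\pi g_i+C'\ell_i,
$$
and the last inequality follows.
\end{proof}

Next we replace each $R_i$ by a graph.

\begin{lemma}\label{lemma-graph}
There are connected graphs $G_i\subset\ov R_i$ of rank $2g_i$, each with one marked vertex on every boundary circle of $\ov R_i$, such that:
\begin{enumerate}
\item $G_i$ has at most $CN_i$ vertices and edges, and at most $C\eta g$ vertices of each colour. Its edges have diameter at most $4r$.
\item The marked vertices are vertices of $W$. The graph $K$ obtained by attaching the $G_i$ to the $1$-skeleton $W^{(1)}$, at the marked vertices only, is connected, and $K\to S$ is $\pi_1$-surjective.
\end{enumerate}
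\end{lemma}

\begin{proof}
About each point of a maximal $r$-separated subset of $S$ draw a circle with radius in $(r,2r)$. By the coarea formula we can choose the radii one at a time so that each circle meets the earlier ones in at most $C$ points and $\partial W$ in at most $C'$ points, all in general position. The open discs bounded by the circles cover $S$. None of them contains a whole circle. None contains a tile either, because the edges of $Z$ are essential loops in $\M$. Therefore the circles cut each $R_i$ into discs.

Subdivide the boundary edges into arcs of length at most $r$. We obtain a cell structure on $\ov R_i$ with at most $C'\ell_i$ vertices within distance $r$ of the boundary. The other vertices number at most $C$ in any $r$-ball. Comparing with area, and using Lemma \ref{lemma-cut} and conditions (3) and (4) of Definition \ref{def-adm}, we get the bounds in (1).

Delete the edges dual to a spanning tree of the dual graph of $\ov R_i$. What remains is a connected graph of rank $2g_i+b_i$ that contains $\partial\ov R_i$ and whose complement is a disc. On each boundary circle delete one edge and mark one vertex of $W$. This is $G_i$. Fold the boundary arcs of the $G_i$ onto $W^{(1)}$, starting from the marked vertices. Folds are $\pi_1$-surjective, and they turn $K$ into a graph embedded in $S$ whose complementary regions are discs. This proves (2).
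\end{proof}

The conjugacy class of $f_*\pi_1(S)$ is therefore determined by the abstract graph $K$, the map $\pi$ on $W^{(1)}$, and the colours of the vertices of the $G_i$. Indeed, these data determine $f|_K$ up to an error smaller than the injectivity radius.

\subsection{The proof of Theorem \ref{thm-upper}}

Put
$$
a=\frac g{e(h-1)},\qquad x(N)=\min\Big(\frac Ng,\eta\Big),\qquad J(N)=\Big(\frac{C'g}{\theta N}\Big)^{C'\theta N}.
$$
By the \emph{decorated graph} $G_i$ we mean the abstract graph, with its colours and marked vertices, and with a record of the surface $Z$ over which each marked vertex lies.

\begin{lemma}\label{lemma-G}
Given $N_i$ and $g_i$, there are at most $|\Col|\,C^{N_i}(Cx(N_i)g)^{2g_i}$ possible decorated graphs $G_i$.
\end{lemma}

\begin{proof}
There are at most $C^{N_i}$ choices for a rooted spanning tree with marked vertices. Colouring outwards from the root gives at most $|\Col|C^{N_i}$ choices. The colour of a marked vertex leaves at most $C_1$ choices for $Z$, and $C_1^{b_i}\le C_1^{\theta N_i}\le2^{N_i}$. The other $2g_i\le CN_i$ edges join vertices of compatible colours, and there are at most $CN_i\,x(N_i)g$ such pairs. So these edges can be added in at most
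$$
\frac{(CN_i\,x(N_i)g)^{2g_i}}{(2g_i)!}\le e^{N_i}(Cx(N_i)g)^{2g_i}
$$
ways.
\end{proof}

We postpone the proof of the next lemma to the following subsection.

\begin{lemma}\label{lemma-W}
Given the $N_i$ and the decorated graphs $G_i$, the number of possibilities for $W^{(1)}$, together with $\pi$ and the points of attachment, is at most
$$
a^{2g-2}\prod_{i=1}^ca^{2-2g_i}J(N_i).
$$
\end{lemma}

By the two lemmas, the number of conjugacy classes in Theorem \ref{thm-upper} is at most $a^{2g-2}\sum_{c\ge1}w^c$, where
$$
w=\sum_{N\ge1/\theta}\ \sum_{2g'\ge N/20}|\Col|\,a^2\,C^NJ(N)\,(Cx(N))^{2g'}.
$$
Since $g/N\le1/x(N)$, we have $J(N)\le2^Nx(N)^{-N/40}$ when $\theta$ is small. If $C\eta\le1/2$, the inner sum is then at most $|\Col|g^2C^Nx(N)^{N/40}$. The constant $C$ here does not depend on $C_1$. We choose $\eta$ so that also $C\eta^{1/80}\le1$. Splitting the sum at $N=\sqrt g$, we get
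$$
w\le|\Col|g^2\sum_{N\ge1/\theta}x(N)^{N/80}\le C|\Col|g^2\big(g^{-1/(160\theta)}+\eta^{\sqrt g/80}\big).
$$
If $\theta$ is small in terms of $k$, then $w\le g^{-k}/2$ for large $g$, and Theorem \ref{thm-upper} follows.

\subsection{The proof of Lemma \ref{lemma-W}}

Put $N=\sum N_i$ and $b=\sum b_i$, so that $N\le8\pi g$ and $b\le\theta N$. Additivity of the Euler characteristic gives
\begin{equation}\label{euler}
b-\chi(W)=2g-2-\sum_i(2g_i-2).
\end{equation}
As $J(N)\le\prod J(N_i)$, it suffices to prove the bound $a^{b-\chi(W)}J(N)$.

Let $W_Z$ be the part of $W$ over $Z$, and $b_Z$ the number of marked vertices attached to it. Every component of $W$ receives a marked vertex. Hence the decorated graphs tell us which $W_Z$ are non-empty, there are at most $\theta N$ of these, and $b_Z\ge\chi(W_Z)$. We consider only such $Z$.

Let $W_Z$ have $n_Z$ vertices, $n_Z-m_{Z,s}$ edges over the $s$-th edge of $Z$, and $n_Z-t_Z$ faces. With $m_Z=\sum_sm_{Z,s}$ we have
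$$
-\chi(W_Z)=(2h_Z-2)n_Z-m_Z+t_Z.
$$
A vertex that is not on a boundary edge has all its edges and faces, so $\sum_Z(m_Z+t_Z)\le C'\theta N$. From (\ref{euler}) and Lemma \ref{lemma-cut} we get
$$
\sum_Z(2h_Z-2)n_Z\le2g+C'\theta N-N/20\le2g,
$$
and so $\sum_Zn_Z\le ea\le g$.

Note that $(C'g)^j/j!\le J(N)$ whenever $j\le C'\theta N$, and that a product of boundedly many factors $J(N)$ has the same form, after enlarging the constant in $J$. In particular the integers $n_Z,m_{Z,s},t_Z$ can be chosen in at most $J(N)$ ways. Fix them, fix $Z$, and omit the index $Z$ from $n$, $m_s$, $m$ and $t$.

Number the vertices of $W_Z$. Its 1-skeleton becomes a $2h_Z$-tuple of partially defined injections of $\{1,\dots,n\}$, which extends in $\prod_sm_s!$ ways to a tuple of permutations. For each extension, the product of commutators $\tau$ fixes at least $n-t$ points, one for each face. There are at most $n^t$ such $\tau$. By the Frobenius formula, the number of tuples with a given $\tau$ is
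$$
(n!)^{2h_Z-1}\sum_\xi\frac{\xi(\tau)}{\xi(1)^{2h_Z-1}}\le(n!)^{2h_Z-1}\sum_\xi\xi(1)^{-2}\le C(n!)^{2h_Z-1},
$$
where $\xi$ runs over the irreducible characters of the symmetric group; for the last bound see \cite{mp}. Each tuple of permutations extends at most $\prod_sn^{m_s}/m_s!$ partial tuples.

The marked vertices can be attached in at most $n^{b_Z}$ ways. They meet every component, so the $n!$ numberings of the vertices give distinct data. Using $n!\le e\sqrt n\,(n/e)^n$, we find that the number of possibilities over $Z$ is at most
\begin{multline*}
C(n!)^{2h_Z-2}\,n^{t+b_Z}\prod_s\frac{n^{m_s}}{(m_s!)^2}\\
\le\Big(\frac ne\Big)^{b_Z-\chi(W_Z)}(en)^{C'}e^{t+b_Z}\prod_s\Big(\frac{n^{m_s}}{m_s!}\Big)^2.
\end{multline*}
The first factor on the right is at most $a^{b_Z-\chi(W_Z)}$. Now multiply over $Z$. The product of the $(en_Z)^{C'}$ is at most $J(N)$ by the inequality of the means, and the product of the $e^{t_Z+b_Z}$ is at most $e^{C'\theta N}$. By the multinomial theorem, the product of all the $n_Z^{m_{Z,s}}/m_{Z,s}!$ is at most $(C'g)^j/j!\le J(N)$, where $j=\sum m_Z$. This proves the lemma.

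\subsection{Counting covers}

The surfaces left out of Theorem \ref{thm-upper} are counted by the following lemma.

\begin{lemma}\label{lemma-covers}
Let $\Lambda<\Gamma$ be a quasifuchsian surface subgroup of genus $h$, and let $d$ be its index in the stabilizer $\wh\Lambda<\Gamma$ of its limit set. The subgroups of index $n$ in $\Lambda$ represent at least $(2/d+o(1))(n!)^{2h-2}$ conjugacy classes in $\Gamma$, with equality if $d\le2$.
\end{lemma}

\begin{proof}
There are $(2+o(1))n(n!)^{2h-2}$ such subgroups \cite{mp}. An element conjugating one to another lies in $\wh\Lambda$, so a class contains at most $dn$ of them. If $d\le2$ then $\Lambda$ is normal in $\wh\Lambda$, and the class of $H$ contains exactly $dn$ of them unless $H$ is normal of prime index in some $H'<\wh\Lambda$. In that case $|\chi(H')|\le(h-1)n$. By the formulas of Frobenius and Frobenius--Schur, $\wh\Lambda$ has at most $C^j(j!)^{|\chi(\wh\Lambda)|}$ subgroups of index $j$. So there are at most $C^nn^{(h-1)n}$ choices for $H'$, and then at most $C^n$ for $H$. This is negligible.
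\end{proof}

For $n=\lfloor(g-1)/(h-1)\rfloor$ and $g$ large, Stirling's formula gives
\begin{equation}\label{stirling}
g^{-2h}\Big(\frac g{e(h-1)}\Big)^{2g}\le(n!)^{2h-2}\le g^{2h}\Big(\frac g{e(h-1)}\Big)^{2g}.
\end{equation}
We always use Theorem \ref{thm-upper} with $k=2h+1$. Summing over the genera up to $g$, and applying (\ref{stirling}) also with $h_Z$ in place of $h$, we obtain:

\begin{corollary}\label{cor-upper}
Among the classes of genus at most $g$ represented by $(\eta,T)$-admissible surfaces, all but $o((n!)^{2h-2})$ are covers of degree $n=\lfloor(g-1)/(h-1)\rfloor$ of members of $\ZZ$ of genus $h$.
\end{corollary}

\section{Counting by genus}

\subsection{Nearly geodesic minimal surfaces}\label{sec-nearly}

We recall three facts.
\begin{itemize}
\item For small $\epsilon$, each $\Sigma\in\Su_\epsilon$ is represented by a unique minimal immersion $f:S\to\M$. It has least area in its homotopy class, and its principal curvatures $\pm\lambda$ satisfy $\lambda=O(\epsilon)$ with a universal constant \cite{uhlenbeck,seppi}.
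\item If $\Sigma_j\in\Su_{\epsilon_j}$ and $\epsilon_j\to0$, then every limit of $\mu(\Sigma_j)$ is a countable convex combination of $\Li$ and the $\mu_Z$. This is a consequence of Ratner's theorem \cite{ratner}; see \cite{lowe-neves,assal}.
\item For every sequence of distinct closed leaves, $\mu_Z\to\Li$ \cite{mozes-shah}.
\end{itemize}

Let $\ZZ$ be a finite set of closed leaves. A point $(p,\Pi)\in\G$ close to one of them determines a nearby oriented geodesic plane. Let $u$ be the hyperbolic sine of the signed distance to this plane, and put
$$
E(p,\Pi)=u(p)^2+\big|du|_\Pi\big|^2.
$$
This smooth function is comparable to the square of the distance to the leaf. Fix a small $s_0<1/2$ such that $E\le s_0$ defines disjoint tubular neighbourhoods of the leaves in $\ZZ$, and set $E=s_0$ outside them. We orient $S$ and regard $E$ as a function on $S$ through the lift $\bar f:S\to\G$. Let $\sigma$ be a universal multiple of $\epsilon^2$ with $\sigma\ge36\lambda^2$.

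\begin{lemma}\label{lemma-subh}
For small $\epsilon$, on the subset $\{E<s_0\}$ of $S$ we have
$$
|\nabla\log(E+\sigma)|\le3,\qquad\Delta\log(E+\sigma)\ge\frac{E+\lambda^2}{2(E+\sigma)}.
$$
\end{lemma}

\begin{proof}
The Hessian of $u$ in $\Ho$ is $u$ times the metric. So its Hessian on $S$ is $uI+wB$, where $B$ is the shape operator and $w$ is the normal derivative of $u$. Write $p=u^2$ and $q=|\nabla u|^2$ on $S$, so that $E=p+q$ and $w^2=1+p-q\in[1/2,2]$. We have $\Delta u=2u$, and the curvature of $S$ is $-1-\lambda^2$. Bochner's formula gives
$$
\Delta E=8p+(4-2\lambda^2)q+4w^2\lambda^2\ge8p+3q+2\lambda^2.
$$
Also $\nabla E=4u\nabla u+2wB\nabla u$, so
$$
|\nabla E|^2\le q(18p+36w^2\lambda^2)\le18pq+2\sigma q.
$$
This gives the first inequality. The second follows from
\begin{align*}
(E+\sigma)\Delta E-|\nabla E|^2&\ge8p^2-7pq+3q^2+\sigma E+2\lambda^2(E+\sigma)\\
&\ge\tfrac12(E+\sigma)(E+\lambda^2),
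\end{align*}
where we used $8p^2-7pq+3q^2\ge\frac12(p+q)^2$.
\end{proof}

\subsection{The proof of Theorem \ref{thm-genus}}

We show that the minimal surfaces in $\Su_\epsilon$ are admissible.

Cover $\G$ by finitely many closed foliation boxes, and cut their three dimensional transversals into closed cubes of a small side $\omega$. Call the product of a plaque and a cube a wafer. Call two wafers compatible if their $\omega$-neighbourhoods are joined by a path of length at most $2$ in a leaf. The wafers compatible with a given one lie within distance $O(\omega)$ of a disc of bounded radius in a leaf. Comparing volumes, we see that their number is bounded independently of $\omega$.

In Section \ref{sec-upper} the relation $r=1/C_0$ served only to reduce the number of parameters: the proof uses just that $1/C_0\le r\le1/100$ and that $100r$ is at most the injectivity radius. We use this freedom here and in the next subsection, and fix $r$ before $C_0$. Take the boxes so small that each projects into an $r$-ball of $\M$, and let the colours be the wafers. This determines $C_0$, and hence $\eta$, independently of $\omega$.

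Choose $\omega$ so that $\Li(D)<\eta/20$ for every colour $D$. Let $\ZZ$ consist of the closed leaves $Z$ that have genus $h$ or satisfy $\mu_Z(D)\ge\eta/20$ for some $D$. By the theorem of Mozes and Shah, $\ZZ$ is finite. Choosing polygons for its members determines $C_1$, and hence $T$. Take $s_0$ so small that, where $E<s_0$, the nearest point projection $\pi$ to the nearby plane has the properties in condition (2) of Definition \ref{def-adm}.

Now let $\epsilon$ be small in terms of all these choices, and let $f:S\to\M$ be a minimal surface in $\Su_\epsilon$. Colour $x\in S$ by a wafer containing $\bar f(x)$, and put
$$
\phi=\min\Big(T,\ T+\log\frac{E+\sigma}{s_0}\Big).
$$
Where $\phi>-1$ we have $E\ge e^{-T-2}s_0\ge\sigma$. So Lemma \ref{lemma-subh} gives condition (1). Condition (2) holds by the choice of $s_0$. Condition (3) holds because $\bar f$ maps a unit geodesic segment to within $O(\epsilon)$ of a unit segment in a leaf.

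The set $\{\phi\ge1\}$ is mapped into the closed set $F=\{E\ge e^{-T-2}s_0\}$, which misses the leaves in $\ZZ$. Every convex combination of $\Li$ and the $\mu_Z$ gives $D\cap F$ mass at most $\eta/20$. The second fact in Section \ref{sec-nearly} holds equally for each orientation of $S$. By compactness, for small $\epsilon$ at most the fraction $\eta/15$ of the area of $S$ is mapped into $D\cap F$. Since $|S|\le4\pi g$, condition (4) holds.

Corollary \ref{cor-upper} now applies to all of $\Stop(g)$. By Lemma \ref{lemma-covers}, an orientable totally geodesic surface, which has two leaves of genus $h$, contributes $(2+o(1))(n!)^{2h-2}$ classes. A non-orientable one, which has one leaf, contributes $(1+o(1))(n!)^{2h-2}$. This proves Theorem \ref{thm-genus}.

\subsection{The proof of Theorem \ref{thm-cover}}

By \cite{km-immersing}, $\Gamma$ has a surface subgroup $\Lambda$, of genus $h$ say, that preserves a minimal plane $P\subset\Ho$ with principal curvatures at most $1/100$. Since $\Lambda$ is separable \cite{agol}, we may pass to a finite cover and assume that $\Lambda$ is the whole stabilizer of its limit set.

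Let $\Gamma_j$ be the product of $\Lambda$ with the intersection of all subgroups of index at most $j$ in $\Gamma$, and put $\M_j=\Gamma_j\backslash\Ho$. By a \emph{lift} we mean one of the closed minimal surfaces $(\Gamma_j\cap\gamma\Lambda\gamma^{-1})\backslash\gamma P$ in $\M_j$, where $\gamma\in\Gamma$. Every lift has genus at least $h$, and at least one has genus $h$.

Chagas and Zalesskii \cite{cz} proved that if one finitely generated subgroup of $\Gamma$ is conjugate into another in every finite quotient of $\Gamma$, then the same is true in $\Gamma$. Hence:
\begin{itemize}
\item[$(*)$] A finitely generated subgroup of $\Gamma$ that is conjugate into $\Gamma_j$ for infinitely many $j$ is conjugate into $\Lambda$.
\end{itemize}

Let $d$ be the distance to $P$. The function $\psi=\log\cosh d$ is smooth on $\Ho$. Its Hessian has the eigenvalues $1/\cosh^2d$ and $\tanh d\,\tanh(d\pm\tau)$, where $\tanh\tau\le1/100$ is the principal curvature at the nearest point of $P$. Adding these in pairs shows that for every tangent 2-plane $\Pi$,
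\begin{equation}\label{convex}
\operatorname{trace}\big(\operatorname{Hess}\psi|_\Pi\big)\ge\tfrac12\tanh^2d.
\end{equation}

\begin{lemma}\label{lemma-tower}
\begin{enumerate}
\item Given $h_1$ and $t$, for $j$ large the lifts of genus at most $h_1$ have disjoint embedded collars of width $t$.
\item Given $\eta>0$, there is $h_1$ such that the following holds for $j$ large. If a unit ball of $\M_j$ carries at least the fraction $\eta/15$ of the area of a closed minimal surface, then its centre is within distance $2$ of a lift of genus at most $h_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_j\in\M_j$. Along a subsequence, $(\M_j,x_j)$ converges geometrically to $H\backslash\Ho$, where $H<\Gamma$ is a limit of conjugates of the $\Gamma_j$. By $(*)$, each finitely generated subgroup of $H$ lies in a conjugate of $\Lambda$. A non-trivial element lies in only finitely many such conjugates, since the translates of $P$ are locally finite. So we may assume that $H<\Lambda$.

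Suppose that $x_j$ stays at bounded distance from a lift of genus at most $h_1$. Along a further subsequence, the corresponding translate of $P$ and its stabilizer $H_0$ in the conjugate of $\Gamma_j$ are constant. Then $H_0<H<\Lambda$, so this translate is $P$ and $H=H_0$. Thus the limit is the normal bundle of the lift, and no second such lift stays at bounded distance. This proves (1).

If (2) fails, there are such balls $B(x_j,1)$, along a subsequence, for which the least genus of a lift within distance $2$ of $x_j$ tends to infinity. The minimal surfaces, normalized to have mass $1$, subconverge to a stationary varifold in $H\backslash\Ho$. It has mass at most $1$, and it gives positive mass to the closed unit ball about the base point. The field $\nabla\psi$ is bounded and has bounded derivative, so by cutting it off we may use it in the first variation formula. By (\ref{convex}) the varifold is supported on $H\backslash P$. By the constancy theorem \cite{simon} it is a positive multiple of $H\backslash P$. So $H\backslash P$ has finite area and is closed. It appears in $\M_j$ as a lift of fixed genus within distance $2$ of $x_j$, a contradiction.
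\end{proof}

Every surface subgroup of $\Gamma_j$ is represented by a least area immersion $f:S\to\M_j$ \cite{schoen-yau}. Its second fundamental form is bounded by a universal constant \cite{schoen}. We show that $f$ is admissible when $j$ is large.

Cover $\M$ by finitely many $r$-balls. The colours are their lifts to $\M_j$, and two are compatible if their distance is at most $1$. This gives condition (3), and determines $C_0$ and $\eta$ independently of $j$. Take $h_1\ge h$ from Lemma \ref{lemma-tower}(2), and let $\ZZ$ consist of the lifts of genus at most $h_1$, with both orientations. They have finitely many isometry types, independently of $j$.

Let $d$ now denote the distance from $f(x)$ to the union of these lifts, and put
$$
\phi=\min\Big(T,\ \tfrac1{10}(\log\cosh d-\log\cosh s)\Big),
$$
where $s<r$ is a small constant. If $d<s$ on a unit ball of $S$, then the signed distance has bounded Hessian there, so its gradient at the centre is $O(\sqrt s)$. Hence the nearest point projection satisfies condition (2). Choose $C_1$ large enough for $\ZZ$ and in terms of $s$. This determines $T$. Take $j$ so large that the collars have width $10T+2$. Then (\ref{convex}) gives condition (1). Since $d\ge10$ where $\phi\ge1$, Lemma \ref{lemma-tower}(2) gives condition (4).

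By Corollary \ref{cor-upper} and Lemma \ref{lemma-covers}, $s(\M_j,g)\sim2m(n!)^{2h-2}$, where $m$ is the number of lifts of genus $h$. Finally, $\Gamma$ has finitely many classes of surface subgroups of genus at most $h$. By $(*)$, for $j$ large every such subgroup of $\Gamma_j$ is a conjugate of $\Lambda$. So $h$ and $m$ are as stated in Theorem \ref{thm-cover}, and the value of $c(\M_j)$ follows from (\ref{stirling}).

\section{Quasicircles and principal curvatures}

For $\Sigma\in\Su_\epsilon$ with minimal surface $S$ of genus $g$, the Gauss--Bonnet formula gives
\begin{equation}\label{gb}
\frac{4\pi(g-1)}{|S|}=1+\en(\Sigma),\qquad\text{where}\quad\en(\Sigma)=\frac1{|S|}\int_S\lambda^2.
\end{equation}
In this section we prove the sharp upper bound on $\en(\Sigma)$, together with a local version of it. Implied constants in this section and the next are universal.

\subsection{The Teichm\"uller norm}

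We regard a Beltrami differential as a field of traceless symmetric endomorphisms $w\mapsto\beta\bar w$ of the tangent planes. On the hyperbolic disc $\D$, let $P$ be the projection of bounded Beltrami differentials onto harmonic ones. It commutes with isometries, and
\begin{equation}\label{proj}
P\nu(0)=\frac3\pi\int_\D\nu\,dx\,dy.
\end{equation}
The infinitesimal Teichm\"uller norm is
$$
\tn\beta=\min\{\|\nu\|_\infty:\ P\nu=P\beta\}.
$$
We have $\tn\beta\le\|\beta\|_\infty$, and $\|\beta\|_\infty\le3\tn\beta$ if $\beta$ is harmonic. For a differential on a closed hyperbolic surface, $P$ and the norm are defined by lifting to $\D$; the competitor $\nu$ need not be invariant. See \cite{gl} for background.

\begin{definition}
We let $\kappa\in(0,9]$ be the supremum of $|X|^{-1}\int_X|\beta|^2$ over all closed oriented hyperbolic surfaces $X$ and all harmonic Beltrami differentials $\beta$ on $X$ with $\tn\beta\le1$.
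\end{definition}

A similar extremal problem defines the asymptotic variance of \cite{aipp}. We call an immersed surface \emph{$\alpha$-flat} if its principal curvatures are at most $\alpha$ in absolute value.

\begin{lemma}\label{lemma-K}
For small $\alpha$, an $\alpha$-flat immersion of a closed oriented surface $S$ in $\M$ is $\pi_1$-injective and quasifuchsian. If $\beta$ is the traceless part of its shape operator, then the least $K$ for which the limit set is a $K$-quasicircle satisfies
$$
\log K=2\tn\beta+O(\alpha^2).
$$
\end{lemma}

\begin{proof}
The first assertion is due to Epstein \cite{epstein}. He shows that the two Gauss maps are homeomorphisms from $\wt S=\D$ onto the components $\Omega_\pm$ of the domain of discontinuity, with the same boundary values. Their Beltrami coefficients are those of $I\pm B$, where $B$ is the shape operator. So they equal $\mu_\pm=\pm\beta+O(\alpha^2)$. Let $d$ be the distance between $[\mu_+]$ and $[\mu_-]$ in the universal Teichm\"uller space. Then $e^{2d}$ is the least dilatation of an orientation reversing map $\Omega_+\to\Omega_-$ that is the identity on the limit set.

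We have $K=e^d$; compare \cite{smirnov}. Indeed, conjugating the reflection in a circle by a $K$-quasiconformal map gives a reflection of dilatation at most $K^2$. Conversely, given a reflection of dilatation $e^{2d}$, uniformize the conformal structure on $\Omega_+$ halfway between the standard one and the one pulled back from $\Omega_-$. Extending by reflection gives an $e^d$-quasiconformal map of the sphere.

The Bers map $\Phi$, from the unit ball of $L^\infty$ to the harmonic differentials, is bounded and holomorphic with $D\Phi_0=P$. Hence $D\Phi_\mu=P+O(\|\mu\|_\infty)$. The Teichm\"uller metric is the path metric of the norm $\inf\{\|\nu/(1-|\mu|^2)\|_\infty:D\Phi_\mu\nu=v\}$. Within distance $O(\alpha)$ of the origin this norm is $(1+O(\alpha))\tn v$. Therefore
$$
d=(1+O(\alpha))\tn{\Phi(\mu_+)-\Phi(\mu_-)}=2\tn\beta+O(\alpha^2).
$$
\end{proof}

By the Ahlfors--Schwarz lemma, the metric of a closed $\alpha$-flat surface is $e^{2\varphi}$ times its hyperbolic metric, with $\varphi=O(\alpha^2)$. If the surface is minimal, then $e^{2\varphi}\beta$ is harmonic and $|\beta|=\lambda$. So for $\Sigma\in\Su_\epsilon$ we have
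\begin{equation}\label{norm}
\tn{e^{2\varphi}\beta}\le\frac\epsilon2+O(\epsilon^2),\qquad\en(\Sigma)\le\frac\kappa4\epsilon^2+O(\epsilon^3).
\end{equation}

\subsection{Cutting off a harmonic differential}

We pull back a Beltrami differential by a local diffeomorphism $\psi$ using the orthogonal part of $d\psi$, so that pointwise norms are preserved. The map $\psi$ may reverse orientation.

\begin{lemma}\label{lemma-transplant}
For every $\theta>0$ there is $\eta>0$ with the following property. Let $V\subset\D$ be open, and let $\psi:V\to\D$ be a smooth map that distorts hyperbolic lengths by a factor at most $1+\eta$. Let $\chi:\D\to[-1,1]$ be $\eta$-Lipschitz and vanish off $V$. If $\beta$ is harmonic and $\tn\beta\le1$, then
$$
\tn{\chi\psi^*\beta}\le1+\theta.
$$
If $\psi$ is a local isometry, then also $\|P(\chi\psi^*\beta)-\chi\psi^*\beta\|_\infty\le\theta$.
\end{lemma}

\begin{proof}
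Choose $\nu$ with $P\nu=\beta$ and $\|\nu\|_\infty\le1$, and put $\zeta=\beta-\nu$. Then $P\zeta=0$ and $\|\zeta\|_\infty\le4$. For the first assertion it suffices to show that $|P(\chi\psi^*\zeta)|\le\theta$ everywhere. By invariance, both estimates need only be checked at the origin.

Take a sequence of data with $\eta\to0$. Along a subsequence, $\chi$ converges locally uniformly to a constant $\chi_0$. If $\chi_0=0$, both quantities tend to $0$ by (\ref{proj}). Otherwise the sets $V$ exhaust $\D$. After composing with isometries, we may assume that $\psi$ converges locally uniformly to the identity. Then $d\psi\to I$ weakly, with operator norm at most $1+o(1)$, on compact sets. So $d\psi\to I$ in $L^2_{\rm loc}$. A change of variables in (\ref{proj}) gives
$$
P(\chi\psi^*\zeta)(0)=\chi_0P\zeta(0)+o(1)=o(1).
$$
If $\psi$ is a local isometry, we may take it to be the identity on larger and larger balls. Then $P(\chi\psi^*\beta)(0)=\chi_0\beta(0)+o(1)$.
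\end{proof}

\begin{lemma}\label{lemma-local}
For every $\theta>0$ there is $C_\theta$ such that the following holds. If $X$ is a closed oriented hyperbolic surface, $\beta$ is harmonic on $X$ with $\tn\beta\le1$, and $\chi:X\to[0,1]$ is smooth, then
$$
\int_X\chi|\beta|^2\le(\kappa+\theta)\int_X\chi+C_\theta\int_X|\nabla\chi|.
$$
\end{lemma}

\begin{proof}
By the coarea formula it suffices to prove that
\begin{equation}\label{local}
\int_R|\beta|^2\le(\kappa+\theta)|R|+C_\theta|\partial R|
\end{equation}
for every subsurface $R$ with smooth boundary.

Suppose first that $\partial R$ is geodesic. Let $X'$ be the double of $R$, let $\psi:X'\to X$ be the folding map, and put $\chi'=\min(1,\eta\,d(\cdot,\partial R))$ on $X'$. Given $\theta'>0$, for small $\eta$ Lemma \ref{lemma-transplant} applies on the universal cover of each component of $X'$. It shows that the harmonic differential $P(\chi'\psi^*\beta)$ has norm at most $1+\theta'$ and is uniformly within $\theta'$ of $\chi'\psi^*\beta$. By the definition of $\kappa$,
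$$
\int_R\chi'^2|\beta|^2\le(\kappa+O(\theta'))|R|.
$$
The part of $R$ where $\chi'<1$ has area at most $\sinh(1/\eta)|\partial R|$, and $|\beta|\le3$. This gives (\ref{local}).

In general we straighten the boundary, as in \cite{kms}. A boundary curve is homotopic to a closed geodesic or to a point. Use the nearest point projection in the annular cover, or the cone in the universal cover. In Fermi or polar coordinates one sees that the homotopy sweeps out an area, counted with multiplicity, at most the length of the curve. The geodesics obtained are simple, and any two are disjoint or equal. Adding the degrees of the homotopies to $1_R$, we get an integer valued function $n$, locally constant off these geodesics, with $\int|1_R-n|\le|\partial R|$. The subsurface $R'=\{n\ge1\}$ has geodesic boundary of length at most $|\partial R|$, and it differs from $R$ by a set of area at most $|\partial R|$. So (\ref{local}) for $R'$ implies it for $R$.
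\end{proof}

\section{The lower bound}

\subsection{Extremal surfaces}

We show that the bound (\ref{norm}) is sharp in every $\M$.

\begin{theorem}\label{thm-lower}
As $\epsilon\to0$, we have $\sup_{\Sigma\in\Su_\epsilon}\en(\Sigma)=\frac\kappa4\epsilon^2+o(\epsilon^2)$.
\end{theorem}

We use two lemmas. The first is a form of the main result of \cite{bowen}.

\begin{lemma}\label{lemma-bowen}
Let $Y$ be a compact connected surface with non-empty boundary. Let $F:\wt Y\to\Ho$ be an immersion, equivariant for a representation $\rho:\pi_1(Y)\to\PSLC$. For every $\delta>0$ there is an immersion in $\M$ of a finite, possibly disconnected, cover of $Y$ which is locally $\delta$-close in $C^2$ to $F$ followed by an isometry.
\end{lemma}

\begin{proof}
Cut $Y$ along arcs into a disc $D\subset\wt Y$, with side pairings $s_1,\dots,s_k$. Partition $\Gamma\backslash\PSLC$ into sets $B_1,\dots,B_d$ of equal measure and small diameter, and choose $\Gamma x_i\in B_i$. By Hall's marriage theorem there are permutations $\tau_j$ such that $B_i\rho(s_j)$ meets $B_{\tau_j(i)}$ for all $i$. They define a cover of $Y$ made of $d$ copies of $D$. Map the $i$-th copy by $x_iF$. These maps nearly agree across the arcs, and we interpolate between them there.
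\end{proof}

The second lemma closes up a surface at a cost proportional to the length of its boundary. Let $\An_\ell$ be the hyperbolic annulus $\{0\le y\le100\}$, where $y$ is the distance from a geodesic boundary circle of length $\ell$. An immersion of a hyperbolic surface in $\M$ is \emph{$\eta$-geodesic} if on each unit ball of the universal cover it is $\eta$-close in $C^2$ to a totally geodesic isometric immersion.

\begin{lemma}\label{lemma-cap}
For every $\alpha>0$ and every sufficiently large $L$ there are $\eta,A_0>0$ with the following property. Let $k\ge1$ be an integer and let $f:\An_{kL}\to\M$ be $\eta$-geodesic. Then there is an $\alpha$-flat immersion of a compact surface, of area at most $A_0k$ and with four boundary circles, which is a copy of $f|_{\{0\le y\le1\}}$ near each of them.
\end{lemma}

We call this surface a \emph{cap}. It need not be connected or orientable. We prove Lemma \ref{lemma-cap} in Section \ref{sec-cap}.

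\begin{proof}[Proof of Theorem \ref{thm-lower}]
Fix a small $\theta>0$. Choose $X$ and a harmonic $\beta$ with $\tn\beta\le1$ for which the mean of $|\beta|^2$ exceeds $\kappa-\theta$. Let $\epsilon$ be small in terms of $\theta$, and put $t=(1-2\theta)\epsilon/2$ and $\alpha=\epsilon^2$. Let $c\subset X$ be a non-separating simple closed geodesic. Passing to a cyclic cover that unwraps $c$, we may assume that its length $L$ is large enough for Lemma \ref{lemma-cap}.

We now make the cut along $c$ negligible, by a device used in \cite{ls}. Let $X_n$ be the $n$-fold cyclic cover dual to $c$, and $c_n$ one lift of $c$. Below, $o(1)$ refers to $n\to\infty$ with everything else fixed. Put
$$
\chi_n=\min\big(1,d(\cdot,c_n)/\sqrt n\big),\qquad\beta_n=P(\chi_n\beta).
$$
Then $\chi_n=1$ outside a fraction $o(1)$ of $X_n$, and $\beta_n=\chi_n\beta+o(1)$ uniformly, by Lemma \ref{lemma-transplant}.

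The Gauss equation $\Delta\varphi=e^{2\varphi}-1+t^2e^{-2\varphi}|\beta_n|^2$ on $X_n$ has constant sub- and supersolutions of size $O(t^2)$, and hence a solution $\varphi=O(t^2)$. As in \cite{uhlenbeck}, it gives an equivariant minimal immersion $F_n:\wt X_n\to\Ho$ with conformal factor $e^{2\varphi}$ and shape operator $te^{-2\varphi}\beta_n$. On every bounded neighbourhood of $c_n$ we have $\beta_n\to0$. There we also have $\varphi\to0$ smoothly, since $0$ is the only bounded solution of $\Delta\varphi=e^{2\varphi}-1$ on $\D$. Thus $F_n$ is $o(1)$-geodesic on such a neighbourhood.

Let $Y_n$ be $X_n$ cut along $c_n$. Attach a copy of $\An_L$ to each boundary circle, extend $F_n$ in the obvious way, and apply Lemma \ref{lemma-bowen} with $\delta=1/n$. We get an immersion in $\M$ of a cover $\wh Y_n$ of $Y_n$, of degree $d$ say, with an $o(1)$-geodesic annulus attached to each boundary circle. Take four copies of $\wh Y_n$, and join the four copies of each boundary circle by a cap. The caps have total area at most $2A_0d$, while $|\wh Y_n|=dn|X|$. Passing to the orientation cover if necessary, we obtain a closed oriented $O(\epsilon)$-flat surface $S$ in $\M$, in which the caps have the fraction $o(1)$ of the area.

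The mean curvature $H$ of $S$ is $O(\epsilon^2)$. Let $\psi$ be the natural map to $X$ from the complement of the caps. For $n$ large, the traceless part of the shape operator of $S$ is
$$
\beta_S=t\chi\psi^*\beta+O(\epsilon^2),
$$
where $\chi=0$ on the caps and $\chi=\pm\chi_n$ on each of the other pieces. The boundary curves of these pieces are nearly geodesic, hence essential. So the components of their preimage in the universal cover are simply connected, and on them $\psi$ lifts to a map to $\D$. It distorts hyperbolic lengths by a factor $1+O(\epsilon^2)$, and $\chi$ is $o(1)$-Lipschitz. By Lemmas \ref{lemma-transplant} and \ref{lemma-K}, each component of $S$ satisfies
$$
\log K\le2t(1+\theta)+O(\epsilon^2)\le\log(1+\epsilon),
$$
and so defines a class in $\Su_\epsilon$.

The curvature of $S$ is $-1-|\beta_S|^2+H^2$. Hence some component has
$$
\frac{4\pi(\text{genus}-1)}{\text{area}}\ge1+t^2(\kappa-2\theta).
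$$
Replacing it by the minimal surface does not increase the area, so its class has $\en\ge t^2(\kappa-2\theta)$. Since $\theta$ is arbitrary, this and (\ref{norm}) prove the theorem.
\end{proof}

\subsection{Surfaces through a given closed geodesic}

By a parallel normal field along a closed geodesic we mean a unit normal field that is parallel along one period. It has one jump, equal to the rotation angle of the geodesic.

\begin{lemma}\label{lemma-through}
For every $\alpha>0$ there is $\delta>0$ with the following property. Let $\gamma$ be a closed geodesic in $\M$ with length at least $1/\delta$ and rotation angle at most $\delta$, and let $n$ be a parallel normal field along $\gamma$. Then some closed $\alpha$-flat surface contains a curve homotopic to $\gamma$, along which its tangent planes are $\alpha$-close to the planes spanned by $\gamma'$ and $n$.
\end{lemma}

\begin{proof}
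We use the construction of \cite{km-immersing}, in the form given in \cite{kw} and \cite[Section 3]{assal}. Let $\epsilon$ be small and $R>R_0(\epsilon)$. A pair of pants in $\M$ is good if its three complex half-lengths are within $\epsilon$ of $R$. If the complex length of $\gamma$ is within $2\epsilon$ of $2R$, the feet of the good pants with cuff $\gamma$ are equidistributed in its unit normal bundle, and in particular they are $\epsilon$-dense. All the good pants, taken with both orientations, can be glued into closed surfaces with twist-bend parameters $1+O(\epsilon/R)$. These surfaces are $(1+O(\epsilon))$-quasifuchsian.

Let $2R$ be the length of $\gamma$. Take the surface that contains a pair of pants with a foot $\epsilon$-close to $n$. Its minimal representative is $O(\epsilon)$-flat. We must control its tangent planes along the whole of $\gamma$.

Lift $\gamma$ to the vertical axis in the upper half space, with this foot at height $1$ and pointing towards $1\in\mathbb C$. From the foot, cross the pants along the short orthogeodesic, move along the next cuff to the nearby foot of the next pants, and repeat. After conjugating by $1/z$ if necessary, the $k$-th cuff that we meet has the endpoint
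$$
p_k=U_1\big(e^{s_1}U_2(\cdots e^{s_{k-1}}U_k(0))\big),\qquad U_j(z)=\frac{z+t_j}{1+t_jz}.
$$
Here $s_j=1+O(\epsilon/R)$. The number $t_j$ is the hyperbolic tangent of half the complex length of an orthogeodesic, so $t_j=e^{-R/2}(1+O(\epsilon))$ by the hexagon formula.

Let $k\le R-10$, and evaluate $p_k$ from the inside. By induction, the value after $i$ of the maps $U_j$ has modulus comparable to $e^{i-R/2}$. If its argument is bounded by $\vartheta$, where $\vartheta$ also bounds the arguments of the $t_j$, then the next argument is bounded by
$$
\big(\vartheta+O(\epsilon/R)\big)\big(1+O(e^{i-R})\big).
$$
Hence $\arg p_k=O(\epsilon)$ and $\log|p_k|=k-R/2+O(1)$. The same reasoning applies to the next two feet of the pants along the axis, at complex distances $R+O(\epsilon)$ and $2R+O(\epsilon)$. So for every height $e^x$ with $0\le x\le2R$, the limit set contains $0$, $\infty$, and a point of argument $O(\epsilon)$ and modulus comparable to $e^x$.

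Rescale such a height to $1$ and let $\epsilon\to0$. The limit sets converge to a round circle, which must be the real line, and the minimal planes converge smoothly to the vertical plane over it. This proves the lemma.
\end{proof}

\subsection{The proof of Lemma \ref{lemma-cap}}\label{sec-cap}

It is enough to make the cap $O(\alpha)$-flat. Let $\delta$ be small in terms of $\alpha$, let $L$ be large in terms of $\delta$, and let $\eta$ be small in terms of $\delta$ and $L$.

We first exchange the long boundary curve for curves of bounded length. Consider the hyperbolic pair of pants with two cuffs of length $L$ whose common perpendicular has length $L$. Its third cuff has length $L'=4L+O(1)$. Take the $k$-fold cyclic cover in which the first two cuffs have connected preimages, the \emph{rims}. The rims have length $kL$ and are joined by $k$ perpendicular \emph{rungs}. The third cuff lifts to $k$ \emph{holes} of length $L'$. The surface lies within distance $1$ of the rims and rungs. Attach a funnel to each hole, and let the \emph{wheel} be the $10$-neighbourhood of the rims and rungs. It is the union of a collar of each rim and a strip about each rung.

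Map both collars by $f$, and map each strip by $f$ up to distance $40$ from its ends. The frame flow of $\M$ is mixing. So, for $L$ large, there is a totally geodesic isometric immersion of each strip that is $O(\delta)$-close to $f$ on these two end pieces. Use it on the middle of the strip, and interpolate between the distances $30$ and $40$ from the ends. The resulting immersion of the wheel is $O(\delta)$-geodesic near the interpolation regions and $\eta$-geodesic elsewhere.

A hole passes through four interpolation regions. So the total curvature of its image, and the total turning of the tangent planes along it, are $O(\delta+\eta L')=O(\delta)$. It follows that the image is $O(\delta)$-close to a closed geodesic $\gamma$ of length between $L'/2$ and $2L'$. The annulus between them has area bounded by a multiple of the total curvature, so parallel transport along the two curves differs by $O(\delta)$. Therefore $\gamma$ has rotation angle $O(\delta)$, and it has a parallel normal field $n$ such that the direction from the hole into its funnel is everywhere $O(\delta)$-close to $n$.

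Two $\alpha$-flat sheets along $\gamma$, whose tangent planes are $O(\alpha)$-close to those spanned by $\gamma'$ and $n$, can be spliced as follows. Spread the jump of $n$ along $\gamma$, and consider the ruled annulus $\exp(yn)$, $0\le y\le5$. Both sheets are normal graphs over it, of functions with $C^2$ norm $O(\alpha)$. Interpolating over $3\le y\le4$, we get an $O(\alpha)$-flat sheet that agrees with the first on the $-n$ side and with the second on the $+n$ side.

Let $q=\lceil1/\alpha\rceil$, and for $0\le j\le q$ let $n_j$ be $n$ rotated by $\pi j/q$. Let $S_j$ be the surface given by Lemma \ref{lemma-through} for $\gamma$ and $n_j$. By Scott's theorem \cite{scott} we may pass to a finite cover in which the given curve is simple and has an embedded collar of width $10$. Cut $S_j$ along this curve, and extend it by a copy of the collar beyond each cut. It now has a $+n_j$ side and a $-n_j$ side along $\gamma$.

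Take two copies of the wheel. At our hole, each lies on the $-n$ side of $\gamma$. Splice the first copy to the $+n_0$ side of $S_0$. For $j<q$, splice the $-n_j$ side of $S_j$ to the $+n_{j+1}$ side of $S_{j+1}$. There remains the $-n_q$ side of $S_q$. Since $-n_q=n$, we can splice it to the second copy of the wheel. Do this for all $k$ holes. The wheels are altered only in their funnels, away from the unit collars of the rims. We obtain an $O(\alpha)$-flat surface whose boundary consists of the four rims.

There are finitely many closed geodesics of length at most $2L'$. For each of them, finitely many normal fields suffice up to an error $\alpha$. So the $S_j$ can be taken from a finite list that depends only on $\M$, $\alpha$ and $L$. Hence the area is at most $A_0k$, and Lemma \ref{lemma-cap} is proved.

\section{Counting by area}

We first show that extremal surfaces equidistribute.

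\begin{theorem}\label{thm-extremal}
Let $\Sigma_j\in\Su_{\epsilon_j}$, where $\epsilon_j\to0$, and suppose that $\en(\Sigma_j)/\epsilon_j^2\to\kappa/4$. Then $\mu(\Sigma_j)\to\Li$.
\end{theorem}

\begin{proof}
Orient the minimal surfaces $S_j$, and let $\mu$ be a subsequential limit of their normalized area measures in $\G$. It suffices to show that $\mu(Z)=0$ for every closed leaf $Z$. Define $E$ and $\sigma_j$ as in Section \ref{sec-nearly}, with $\ZZ=\{Z\}$. Fix a smooth $\psi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For $0<s<s_0/3$, define on $S_j$ the function
$$
\chi_j=\psi\Big(\log\frac{E+\sigma_j}s\Big).
$$
Write $\langle\cdot\rangle$ for the mean over $S_j$, and put $\omega(s)=\mu\{0<E\le3s\}$. Then $\liminf\langle\chi_j\rangle\ge\mu(Z)$, and the gradient bound in Lemma \ref{lemma-subh} gives $\limsup\langle|\nabla\chi_j|\rangle=O(\omega(s))$.

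By the same lemma, $\Delta\log(E+\sigma_j)\ge\lambda^2/(2\sigma_j)$ on the support of $\chi_j$. Integrating by parts, we get
$$
\langle\chi_j\lambda^2\rangle\le6\sigma_j\langle|\nabla\chi_j|\rangle.
$$
On the other hand, (\ref{norm}) and Lemma \ref{lemma-local} give, for every $\theta>0$,
$$
\langle(1-\chi_j)\lambda^2\rangle\le(1+o(1))\frac{\epsilon_j^2}4\Big((\kappa+\theta)\langle1-\chi_j\rangle+C_\theta\langle|\nabla\chi_j|\rangle\Big).
$$
Add the two inequalities, divide by $\epsilon_j^2/4$, and let $j\to\infty$. Since $\sigma_j=O(\epsilon_j^2)$, we obtain
$$
\kappa\le(\kappa+\theta)(1-\mu(Z))+O\big((1+C_\theta)\,\omega(s)\big).
$$
Letting $s\to0$ and then $\theta\to0$ gives $\mu(Z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-area}]
Fix a small $\epsilon$ and put $\en_\epsilon=\sup_{\Sigma\in\Su_\epsilon}\en(\Sigma)$. By (\ref{gb}), a class in $\Sgeo(A)$ with $\en\le x$ has genus at most $1+(1+x)A/4\pi$. By (\ref{km}), the number of such classes is at most
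$$
A^{(1+x+o(1))A/2\pi}.
$$
By Lemma \ref{lemma-covers}, the covers of a fixed $\Sigma\in\Su_\epsilon$ give at least $A^{(1+\en(\Sigma)-o(1))A/2\pi}$ classes in $\Sgeo(A)$. Therefore
$$
\lim_{A\to\infty}\frac{\log|\Sgeo(A)|}{A\log A}=\frac{1+\en_\epsilon}{2\pi},
$$
and Theorem \ref{thm-lower} gives the stated expansion.

The same two bounds show that the proportion of classes in $\Sgeo(A)$ with $\en\ge\en_\epsilon-\epsilon^3$ tends to $1$. By Theorems \ref{thm-lower} and \ref{thm-extremal}, when $\epsilon$ is small enough every such class satisfies $\mu(\Sigma)\in\mathcal U$.
\end{proof}

\end{document}
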